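# The defocusing cubic wave equation in three dimensions without symmetry: global well-posedness for $s>1/2$ and scattering in critical $L^p$ spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing cubic wave equation on $\mathbb R^{1+3}$ is globally well-posed in $H^s\times H^{s-1}$ for every $s>1/2$. We also prove global existence and scattering for all data in the scale-invariant spaces $\dot W^{3/p-1,p}\times\dot W^{3/p-2,p}$, $1<p<2$. No symmetry or smallness is assumed. The proof uses the fluxes of a modified energy through null planes and light cones.

## 1. Introduction

We consider real solutions of
$$u_{tt}-\Delta u+u^3=0,\qquad (u,u_t)|_{t=0}=(u_0,u_1),\qquad x\in\mathbb R^3. \tag{1.1}$$
The problem is locally well-posed in $H^s\times H^{s-1}$ for $s\ge1/2$ [LS] and ill-posed below the scaling exponent $1/2$ [CCT]. Global existence and scattering are conjectured for all data in $\dot H^{1/2}\times\dot H^{-1/2}$.

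**Previous results.** For general data, Kenig, Ponce and Vega [KPV] proved global well-posedness for $s>3/4$; see also [GP, BC]. The best threshold known to us is Roy's $s>13/18$ [R]. Su and Zhao [SZ] recently reached $s>1/2$ for the cubic Schrödinger equation. They state the corresponding result for (1.1) as an expectation and leave it open.

At critical regularity, Dodson proved global existence and scattering for *radial* data in $\dot B^2_{1,1}\times\dot B^1_{1,1}$ [D2], and then for radial data in $\dot H^{1/2}\times\dot H^{-1/2}$ [D3]. Without symmetry, he proved global well-posedness for energy-subcritical wave equations in $L^1$-based critical Besov spaces [D4]. Scattering for data of finite conformal energy is classical.

**New results.**

**Theorem 1.** *For every $s>1/2$, equation (1.1) is globally well-posed in $H^s(\mathbb R^3)\times H^{s-1}(\mathbb R^3)$.*

**Theorem 2.** *Let $1<p<2$ and*
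$$(u_0,u_1)\in\mathcal W_p:=\dot W^{3/p-1,p}(\mathbb R^3)\times\dot W^{3/p-2,p}(\mathbb R^3).$$
*Then the solution of (1.1) is global, belongs to $L^4(\mathbb R^{1+3})$, and scatters in $\dot H^{1/2}\times\dot H^{-1/2}$ in both time directions.*

Theorem 1 is optimal except for the endpoint. The spaces $\mathcal W_p$ are scale invariant, increase with $p$, and contain $\dot B^2_{1,1}\times\dot B^1_{1,1}$. The limiting space $\mathcal W_2$ is $\dot H^{1/2}\times\dot H^{-1/2}$. We do not settle that endpoint.

**Method.** We start from the idea of Dodson's paper [D1] on the cubic Schrödinger equation. For critical data based on $L^p$, the solution splits after a short time into a dispersing free wave and a better remainder. One then modifies the energy of the remainder so that the time derivative falls on the free wave. For a free wave $z$ and a remainder $w$, the modified energy density here is
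$$\tfrac12w_t^2+\tfrac12|\nabla w|^2+\tfrac14(w+z)^4 .$$

In [D1] the remainder has finite energy and Gronwall's inequality applies. Our remainder is only slightly better than critical, so we truncate it in frequency, as in the I-method [CKSTT], and use the *local* conservation law for the modified energy. The flux through light cones controls the interaction with $z$. The flux through null planes controls the interaction with all high-frequency waves, with only a logarithmic loss in the length of the time interval.

The null-plane estimate combines Tataru's plane-wave decomposition [T] with the Cauchy–Schwarz argument of velocity averaging [GLPS]. Our induction on frequency descends from Dodson's long-time Strichartz estimates. Su and Zhao [SZ] use a closely related induction, together with logarithmic bilinear bounds and band-limited weights, for the Schrödinger equation.

## 2. Preliminaries

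Let $P_{\le M}=\varphi(D/M)$, where $\varphi$ is smooth, real and radial, equals $1$ on $|\xi|\le1$, and vanishes for $|\xi|\ge2$. For dyadic $K,M$ put
$$P_{>M}=1-P_{\le M},\qquad P_K=P_{\le K}-P_{\le K/2},\qquad \tilde P_K=P_{K/2}+P_K+P_{2K}.$$
"Spectrum" means spatial Fourier support. For functions of $(t,x)$, $\|\cdot\|_q$ is the space-time $L^q$ norm over the time interval under discussion.

Set $S(t)=e^{-it|D|}$ and $\psi=u+i|D|^{-1}u_t$. Then (1.1) becomes
$$\psi(t)=S(t-t_0)\psi(t_0)-i\int_{t_0}^tS(t-s)|D|^{-1}u^3(s)\,ds .$$
A solution has $\psi\in C_t\dot H^{1/2}$ and $u\in L^4_{t,\rm loc}L^4_x$. The Strichartz estimates are
$$\|S(t)f\|_4\lesssim\|f\|_{\dot H^{1/2}},\qquad \Big\|\int_{t_0}^tS(t-s)|D|^{-1}F\,ds\Big\|_{L^4\cap L^\infty_t\dot H^{1/2}}\lesssim\|F\|_{4/3}. \tag{2.1}$$

We use their standard consequences [LS]:

- Each datum in $\dot H^{1/2}$ has a unique maximal solution. It extends past any finite time up to which $\|u\|_4$ is finite, and it scatters if $u\in L^4(\mathbb R^{1+3})$.
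- For $1/2<s<1$, the problem is locally well-posed in $H^s\times H^{s-1}$, with the same continuation criterion. Sufficiently small data give solutions on any prescribed bounded interval.
- Two locally $L^4$ solutions with the same data on the base of a backward light cone agree in that cone.

Define
$$\|\zeta\|_{B_p}=\sup_KK^{3/p-1}\|P_K\zeta\|_{L^p},\qquad \mathcal B=\{\zeta\in\dot H^{1/2}:\ \|\zeta\|_{B_p}<\infty\text{ for some }p<2\}.$$
By Bernstein's inequality, $\mathcal B$ is a vector space and we may always take $p\in[3/2,2)$. Data in $\mathcal W_p$, $p<2$, satisfy $\psi(0)\in\mathcal B$.

## 3. A bilinear estimate from null-plane flux

Let $J=[t_0,t_1]$ have length at most $L$, where $L\ge3$, and put $\Lambda=\log L$. For $a\in C(J;\dot H^1)$ with bounded spectrum, define
$$\|a\|_{\mathcal F}^2=\sup_{t\in J}\|\nabla a(t)\|_{L^2}^2+\sup_{\omega\in S^2,\ \sigma\in\mathbb R}\int_J\int_{x\cdot\omega=t+\sigma}|\omega\times\nabla a|^2\,dS\,dt .$$
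This norm is invariant under conjugation and spatial translation. Hence spatial convolution with a finite measure is bounded on it. No equation is imposed on $a$.

For real $m\in C_c^\infty(0,\infty)$ and $g\in L^2(S^2\times\mathbb R)$, let
$$\mathcal T_mg(x)=\int_{S^2}\tilde g(\omega,x\cdot\omega)\,d\omega,\qquad \tilde g=m(D_\sigma/K)g .$$
In polar coordinates, $\widehat{\mathcal T_mg}(\rho\omega)=c\rho^{-2}m(\rho/K)\hat g(\omega,\rho)$. Therefore
$$\|\mathcal T_m\|_{L^2\to L^2}\lesssim K^{-1},\qquad \mathcal T_{m_1}\mathcal T_{m_2}^*=c'|D|^{-2}(m_1m_2)(|D|/K). \tag{3.1}$$

**Lemma 3.1.** *For $K\ge1/L$ and $g=g(t,\omega,\sigma)$,*
$$\|a(t)\,S(t)\mathcal T_mg(t)\|_2\lesssim_m K^{-1}\log^{1/2}(2+KL)\,\|a\|_{\mathcal F}\,\|g\|_{L^2_{\omega,\sigma}L^\infty_t}.$$

*Proof.* Write
$$\phi(t,x)=S(t)\mathcal T_mg(t)=\int_{S^2}\tilde g(t,\omega,x\cdot\omega-t)\,d\omega .$$
Let $g^*=\sup_t|\tilde g|$, so that $\|g^*\|_{L^2}\lesssim\|g\|_{L^2L^\infty_t}$.

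Bernstein's inequality gives $\|P_{\le1/L}a\|_{L^2_tL^\infty_x}\lesssim\|a\|_{\mathcal F}$. Together with (3.1), this handles $P_{\le 1/L}a$.

Now let $b$ have spectrum in $|\xi|\ge1/L$. On any plane,
$$\int|b(t)|^2dS\le2\|b(t)\|_{L^2}\|\nabla b(t)\|_{L^2}\le2L\|\nabla b(t)\|_{L^2}^2.$$
Thus
$$\int_J\int_{x\cdot\omega=t+\sigma}\big(L^{-2}|b|^2+|\omega\times\nabla b|^2\big)\,dS\,dt\lesssim\|b\|_{\mathcal F}^2. \tag{3.2}$$

Suppose first that $b\phi$ has spectrum in $|\xi|\ge cK$. For such $\xi$,
$$\int_{S^2}\frac{d\omega}{L^{-2}+|\omega\times\xi|^2}\lesssim K^{-2}\log(2+KL).$$
Put $G_\omega=b\,\tilde g(t,\omega,x\cdot\omega-t)$. By Cauchy–Schwarz in $\omega$,
$$|\widehat{b\phi}(t,\xi)|^2\lesssim \frac{\log(2+KL)}{K^2}\int_{S^2}(L^{-2}+|\omega\times\xi|^2)|\widehat{G_\omega}(t,\xi)|^2\,d\omega .$$
The operator $\omega\times\nabla$ annihilates functions of $x\cdot\omega$. So Plancherel's theorem gives
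$$\|b\phi\|_2^2\lesssim\frac{\log(2+KL)}{K^2}\int_{S^2}\iint\big(L^{-2}|b|^2+|\omega\times\nabla b|^2\big)\,g^*(\omega,x\cdot\omega-t)^2\,dx\,dt\,d\omega .$$
Foliating by the planes $x\cdot\omega-t=\sigma$ and using (3.2) proves the estimate in this case.

For general $b$, split $g$ into finitely many pieces, each supported in a cap $\omega\cdot e\ge1/2$. Then $\phi$ has spectrum in $K\Gamma$ for a fixed compact set $\Gamma\subset\{\xi\cdot e>0\}$. Choose $n\in C_c^\infty(\{\xi\cdot e<0\})$ equal to $1$ near $-\Gamma$, and put $b_1=n(D/K)b$. Both $(b-b_1)\phi$ and $\overline{b_1}\phi$ have spectrum in $|\xi|\ge cK$. Since $|b_1\phi|=|\overline{b_1}\phi|$, the first case applies. ∎

**Lemma 3.2.** *Let $1/L\le M\le1$, and set*
$$\phi=P_{>M}\Big(S(t-t_0)f-i\int_{t_0}^tS(t-s)|D|^{-1}(F+bG)\,ds\Big),$$
$$\mathcal N=\|P_{>M}f\|_{\dot H^{1/2}}+\|F\|_{4/3}+\Lambda^{1/2}\|b\|_{\mathcal F}\|G\|_2 .$$
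*Then*
$$\|\phi\|_{L^\infty_t\dot H^{1/2}}+\|\phi\|_4\lesssim_M\mathcal N,\qquad \|a\phi\|_2\lesssim_M\Lambda^{1/2}\|a\|_{\mathcal F}\,\mathcal N .$$

*Proof.* Let $\kappa_K^2=K^{-1}\log(2+KL)$, so that $\sum_{K\ge M}\kappa_K\lesssim_M\Lambda^{1/2}$. By (3.1) we can choose $m_1,m_2$, independent of $K$, with $|D|^{-1}P_K=K\mathcal T_{m_1}\mathcal T_{m_2}^*$. Lemma 3.1 with $g=K\mathcal T_{m_2}^*|D|f$ gives
$$\|aS(t)P_Kf\|_2\lesssim\kappa_K\|a\|_{\mathcal F}\|f\|_{\dot H^{1/2}}.$$
Summing in $K$ proves the homogeneous estimate. Its dual is
$$\Big\|\int_JS(-s)|D|^{-1}P_{>M}(bG)\,ds\Big\|_{\dot H^{1/2}}\lesssim_M\Lambda^{1/2}\|b\|_{\mathcal F}\|G\|_2 .$$

The Christ–Kiselev lemma [CK] says that a bounded integral operator from $L^{q_1}_t$ to $L^{q_2}_t$, with $q_1<q_2$, stays bounded when its kernel is restricted to $s<t$. Apply it with $(q_1,q_2)=(4/3,2)$ and $(2,4)$. With (2.1), this gives every assertion except the contribution of $bG$ to $\|a\phi\|_2$.

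The frequency-$K$ part of that Duhamel term is $-iS(t)\mathcal T_{m_1}g(t)$, where
$$g(t)=K\int_{t_0}^t\mathcal T_{m_2}^*S(-s)(bG)(s)\,ds .$$
The dual of Lemma 3.1 gives
$$\|g\|_{L^2_{\omega,\sigma}L^\infty_t}\le K\|\mathcal T_{m_2}^*S(-s)(bG)\|_{L^2_{\omega,\sigma}L^1_s}\lesssim\log^{1/2}(2+KL)\|b\|_{\mathcal F}\|G\|_2 .$$
By Lemma 3.1 the contribution is $O(\kappa_K^2\|a\|_{\mathcal F}\|b\|_{\mathcal F}\|G\|_2)$. Sum in $K$. ∎

## 4. The dispersing free wave

Fix $p\in[3/2,2)$, put $\gamma=\frac{2-p}{2(p-1)}\in(0,\frac12]$, and suppose $\|\zeta\|_{B_p}\le A$. Constants may depend on $p$ and $A$.

Whenever $R=K\tau\ge1$, there is a splitting
$$P_K\zeta=\tilde P_Kg_K+\zeta_K',\qquad K^2\|g_K\|_{L^1}\lesssim R^{1/8},\qquad \|\zeta_K'\|_{\dot H^{1/2}}\lesssim R^{-\gamma/8}. \tag{4.1}$$
To see this, rescale to $K=1$ and let $g_1$ be the restriction of $P_1\zeta$ to $\{|P_1\zeta|>\lambda\}$. Then $\|g_1\|_{L^1}\lesssim\lambda^{1-p}$ and $\|P_1\zeta-g_1\|_{L^2}\lesssim\lambda^{1-p/2}$. Take $\lambda^{1-p}=R^{1/8}$.

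For $m\in C_c^\infty(0,\infty)$ and $K|t|\ge1$, the standard stationary phase bound for the kernel of $S(t)m(|D|/K)$ is
$$CK^2|t|^{-1}\varpi_K^4,\qquad \varpi_K(t,x)=\langle K(|x|-|t|)\rangle^{-1}. \tag{4.2}$$
Direct integration gives
$$\|\varpi_K(t)\|_{L^4_x}^4\lesssim t^2/K,\qquad \|t^{-1}\varpi_K\|_{L^4(|t|\ge\tau)}\lesssim R^{-1/4}. \tag{4.3}$$
In particular,
$$\|S(t)\tilde P_Kg_K\|_{L^4(|t|\ge\tau)}\lesssim R^{-1/8}. \tag{4.4}$$
Treat $\zeta_K'$, and the case $K\tau<1$, by (2.1) and Bernstein's inequality. We obtain
$$\|S(t)P_K\zeta\|_{L^4(|t|\ge\tau)}\lesssim\langle K\tau\rangle^{-\gamma/8},\qquad \|S(t)P_K\zeta\|_{L^4_x}\lesssim K^{1/4}\langle Kt\rangle^{-\gamma/8}. \tag{4.5}$$

## 5. The long-time estimate

Define
$$\|f\|_Y=\|\min(|D|,|D|^{1/2})f\|_{L^2},\qquad \mathcal D_\zeta(t)=\|\psi(t)-S(t)\zeta\|_Y+\|P_{\le1}u(t)\|_{L^4_x}^2 .$$

**Proposition 5.1.** *Let $0<\theta\le\gamma/100$ and $L\ge L_0(p,A,\theta)$. Let $I=[t_0,t_1]\subset\{L^{1/2}\le|t|\le L\}$. Suppose that $\zeta,\psi(t_0)\in\dot H^{1/2}$, $\|\zeta\|_{B_p}\le A$, and $\mathcal D_\zeta(t_0)\le L^{-\theta}$. Then the solution exists on $I$, and $\mathcal D_\zeta\le L^{-\theta/2}$ there.*

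The point is that $\theta$ may be arbitrarily small.

*Proof.* Constants may depend on $p,A,\theta$, but not on $L$. Put
$$\eta=L^{-\theta},\qquad \varepsilon=\Lambda^2\eta,\qquad \tau=L^{1/2},\qquad \Pi=P_{\le1}.$$
Note that $\eta^2\ge L^{-1/100}$.

**Step 1: the modified energy.** Using (4.1), let
$$Z(t)=S(t)\sum_{K\ge L^{-1/8}}\tilde P_Kg_K .$$
In this sum $R=K\tau\ge L^{3/8}$. By (4.1), (4.4) and $\|P_K\zeta\|_{\dot H^1}\lesssim K^{1/2}$,
$$\|S(t)\zeta-Z(t)\|_Y\lesssim L^{-1/16}+L^{-3\gamma/64}\lesssim\eta,\qquad \|Z\|_{L^4(I\times\mathbb R^3)}\lesssim L^{-3/64}\le\eta^2. \tag{5.1}$$

Set
$$U=\Pi u,\qquad z=\Pi\operatorname{Re}Z,\qquad w=U-z,$$
so that $w+i|D|^{-1}w_t=\Pi(\psi-Z)$. Let
$$e=\tfrac12w_t^2+\tfrac12|\nabla w|^2+\tfrac14U^4,\qquad E(t)=\int e\,dx .$$
Then $E(t_0)\lesssim\eta^2$. Since $w_{tt}-\Delta w=-\Pi u^3$,
$$\partial_te-\operatorname{div}(w_t\nabla w)=Q:=U^3z_t+w_t(U^3-\Pi u^3). \tag{5.2}$$
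These functions are band-limited, and $u^3\in C_tL^1_x$. This justifies (5.2) and its integration below.

Let $d$ range over the functions $x\cdot\omega+c$ and $\pm|x-y|+c$. The sets $\{d(x)=t\}$ are null planes and light cones. For $J=[t_0,t']\subset I$ inside the lifespan, put
$$\mathcal E=\sup_JE+\|w\|_{\mathcal F}^2+\|w_t\|_{\mathcal F}^2+\sup_d\int_J\int_{d=t}U^4\,dS\,dt .$$

If $H$ has spectrum in $|\xi|\le2$, it is reproduced by a Schwartz kernel. Hence, for $q=2,4$,
$$|H|^q+|\nabla H|^q\lesssim\langle\cdot\rangle^{-4}*|H|^q. \tag{5.3}$$
The integral of the left side over any plane or sphere is therefore $O(\|H\|_{L^q}^q)$. It follows that $\mathcal E$ is finite and continuous in $t'$, and is $O(\eta^2)$ at $t'=t_0$.

We make the bootstrap assumption
$$\mathcal E^{1/2}+\|P_{>1}\psi\|_4\le\Lambda\eta\ \ (\le1) \tag{5.4}$$
on $J$, and will improve the right side to $C\eta$.

**Step 2: interaction with the free wave.** Write $v^y(t,x)=v(t,x+y)$, and define
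$$\|\phi\|_X=\|\phi\|_4+\varepsilon^{-1}\sup_y\big(\|w^y\phi\|_2+\|w_t^y\phi\|_2\big).$$
Spatial convolution with a finite measure is bounded on $X$. We have $u=w+h$, where $h=z+P_{>1}u$ satisfies $\|h\|_4\lesssim\varepsilon$. Therefore
$$\|v\phi\|_2\lesssim\varepsilon\|\phi\|_X \tag{5.5}$$
whenever $v$ is a spatial convolution of $u$, $w$ or $w_t$ with a measure of total variation $O(1)$.

We claim that
$$\|Z\|_X\lesssim\eta,\qquad \|U^3z_t\|_1\lesssim\eta^2. \tag{5.6}$$
Foliating by the cones $|x|-|t|=c$ and using (5.4) gives $\|U^y\varpi_K\|_4\lesssim K^{-1/4}$, uniformly in $y$. By (4.1)–(4.3) and the inequalities of Minkowski and Hölder,
$$\|U^yZ\|_2\lesssim\sum_{K\ge L^{-1/8}}R^{1/8}K^{-1/4}R^{-1/4}\lesssim L^{-1/64},$$
$$\|U^3z_t\|_1\lesssim\sum_{L^{-1/8}\le K\le8}K\,R^{1/8}K^{-3/4}R^{-1/4}\lesssim L^{-1/16}.$$
By (5.3), the integral of $w_t^2$ over any sphere is $O(1)$. Hence $\|w_t^y\,t^{-1}\varpi_K\|_2\lesssim R^{-1/2}$, and
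$$\|w_t^yZ\|_2\lesssim\sum_{K\ge L^{-1/8}} R^{-3/8}\lesssim\eta^2.$$
Finally, $\|z^yZ\|_2\lesssim\eta^4$ by (5.1). Since $w=U-z$, these bounds prove (5.6).

**Step 3: high frequencies.** Let $X_M=\|P_{>M}\psi\|_X$ for a fixed dyadic $M\le1$. Put
$$l=P_{\le M/8}u,\qquad r=u-l,\qquad w'=P_{\le M/8}w,\qquad h'=P_{\le M/8}h.$$
Then $P_{>M}(l^3)=0$. Since $|u^3-l^3|\lesssim|r|(u^2+l^2)$, we can write
$$u^3-l^3=q(h^2+h'^2)+w(qw)+w'(qw'),\qquad |q|\lesssim|r| .$$
The first term has $L^{4/3}$ norm $O(\varepsilon^2X_{M/8})$. By (5.4) and (5.5),
$$\Lambda^{1/2}\|w\|_{\mathcal F}\|qw\|_2+\Lambda^{1/2}\|w'\|_{\mathcal F}\|qw'\|_2\lesssim\varepsilon^2X_{M/8}.$$
Also $\|P_{>M}(\psi-Z)(t_0)\|_{\dot H^{1/2}}\lesssim_M\eta$. Lemma 3.2 applied to $P_{>M}(\psi-Z)$, together with (5.6), yields
$$X_M+\|P_{>M}(\psi-Z)\|_{L^\infty_t\dot H^{1/2}}\le C_M\big(\eta+\varepsilon^2X_{M/8}\big). \tag{5.7}$$

We also need a crude bound. Write $\psi=P_{>1}\psi+\Pi Z+(w+i|D|^{-1}w_t)$. By (5.4) and Bernstein's inequality, $\|P_{>M}\psi\|_4\lesssim_M\varepsilon L^{1/4}$. Moreover $\|w\|_4+\|w_t\|_4\lesssim L^{1/4}$. Hence $X_M\lesssim_ML^{1/2}$.

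Iterate (5.7) $n=\lceil1/\theta\rceil$ times. Only finitely many values of $M$ occur, and they do not depend on $L$. Since $\varepsilon^{2n}L^{1/2}\le\Lambda^{4n}L^{-3/2}\lesssim\eta$, we obtain
$$X_1+X_{1/8}+X_{1/64}+\|P_{>1}(\psi-Z)\|_{L^\infty_t\dot H^{1/2}}\lesssim\eta. \tag{5.8}$$

**Step 4: the error in the conservation law.** Suppose that $\|\beta\|_\infty\lesssim1$ and that $\beta(t,\cdot)$ has spectrum in $|\xi|\le1/8$. We claim that
$$\Big|\int_J\int\beta Q\,dx\,dt\Big|\lesssim\eta^2. \tag{5.9}$$
The term $U^3z_t$ is covered by (5.6). For the other term, put
$$l=P_{\le1/8}u,\qquad r=u-l,\qquad l_0=P_{\le1/64}u,\qquad l_1=l-l_0=P_{\le1/8}P_{>1/64}u.$$
By (5.8), $\|r\|_X+\|l_1\|_X\lesssim\eta$. Since $U=l+\Pi r$ and $\Pi l^3=l^3$,
$$U^3-\Pi u^3=3\mathcal C+\mathcal R,\qquad \mathcal C=l_0^2\,\Pi r-\Pi(l_0^2r),$$
where
$$\mathcal R=3\big[(l+l_0)l_1\Pi r-\Pi((l+l_0)l_1r)\big]+3\big[l(\Pi r)^2-\Pi(lr^2)\big]+(\Pi r)^3-\Pi r^3 .$$

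Write each outer $\Pi$ as a convolution. Then $\mathcal R$ is an integrable superposition of products $v\phi_1\phi_2$, with $v$ as in (5.5) and $\|\phi_i\|_X\lesssim\eta$. Each of these satisfies
$$\|w_tv\phi_1\phi_2\|_1\le\|w_t\phi_1\|_2\|v\phi_2\|_2\lesssim\varepsilon^2\eta^2 .$$

The function $l_0^2$ has spectrum in $|\xi|\le1/16$, so $\mathcal C$ has spectrum in $|\xi|\ge15/16$. It is thus orthogonal to $\beta P_{\le1/8}w_t$, and we may replace $w_t$ by
$$P_{>1/8}w_t=|D|\Pi\operatorname{Im}P_{>1/8}(\psi-Z).$$
This has $X$ norm $O(\eta)$, because $|D|\Pi$ has an integrable kernel. Pair it with one factor $l_0$, and pair $r$ with the other. Then (5.5) again gives $O(\varepsilon^2\eta^2)$. This proves (5.9).

**Step 5: recovering the energy and the fluxes.** Taking $\beta$ to be the indicator of a time interval gives $\sup_JE\lesssim\eta^2$.

Next integrate (5.2) over $\{d(x)>t\}$. Since $|\nabla d|=1$ and $e\ge0$,
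$$\Phi(d):=\int_J\int_{d=t}\Big(\tfrac12|\nabla w+w_t\nabla d|^2+\tfrac14U^4\Big)dS\,dt\le E(t_0)+\int_J\int_{d>t}Q\,dx\,dt .$$
Choose an integrable function $\chi\gtrsim\langle\cdot\rangle^{-4}$ with spectrum in $|\xi|\le1/8$. For example, take $\chi=\langle\cdot\rangle^{-4}*|\rho|^2$, where $\rho\neq0$ is Schwartz with spectrum in $|\xi|\le1/16$. The weight
$$\beta(t,x)=\int\chi(y)\mathbf 1_{\{d(x+y)>t\}}\,dy$$
is admissible in (5.9). Consequently
$$\int\chi(y)\,\Phi(d(\cdot+y))\,dy\lesssim\eta^2. \tag{5.10}$$

By (5.3) with $H=U$, this gives $\int_J\int_{d=t}U^4\lesssim\eta^2$ for every $d$. For $d=x\cdot\omega+c$, apply (5.3) to $H=\nabla w+\omega w_t$, and observe that
$$\omega\times\nabla w=\omega\times H,\qquad \omega\times\nabla w_t=-\operatorname{curl}H .$$
Thus (5.10) and the energy bound give $\|w\|_{\mathcal F}+\|w_t\|_{\mathcal F}\lesssim\eta$.

Together with (5.8), this improves (5.4) to $C\eta$. For large $L$, continuity now gives these bounds on every $J$. They imply $\|u\|_4\lesssim L^{1/4}$, so the solution exists on all of $I$. Finally, (5.1), (5.8) and $E\lesssim\eta^2$ give $\mathcal D_\zeta\le C\eta\le L^{-\theta/2}$. ∎

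## 6. Continuation, and proof of Theorem 1

**Proposition 6.1.** *Suppose $\psi(t_*)=S(t_*)\zeta+f$, where $\zeta\in\mathcal B$ and $f\in\dot H^{1/2}\cap\dot H^s$ for some $s>1/2$.*

*(a) If $t_*>0$, the solution exists on $[t_*,\infty)$.*

*(b) If $t_*<0$, the solution exists on the closed interval $[t_*,0]$.*

*Proof.* We may assume $s\le3/4$. Put $\psi^N(t,x)=N^{-1}\psi(t/N,x/N)$, and rescale $\zeta$ and $f$ in the same way. The norms $\|\zeta^N\|_{B_p}$ are uniformly bounded, and
$$\|f^N\|_Y+\|P_{\le1}f^N\|_{L^4}\lesssim\|f^N\|_{\dot H^s}\lesssim N^{1/2-s}.$$
By (4.5), $\|P_{\le1}S(t)\zeta^N\|_{L^4_x}\lesssim|t|^{-\gamma/8}$. So, for $N\ge1$, the rescaled solution satisfies
$$\mathcal D_{\zeta^N}(Nt_*)\lesssim N^{1/2-s}+N^{-\gamma/4}. \tag{6.1}$$
Fix $0<\theta<\min(s-\frac12,\gamma/100)$.

(a) Given $T>t_*$, apply Proposition 5.1 with $L=NT$ and $I=[Nt_*,NT]$. Its hypotheses hold for large $N$ by (6.1).

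(b) Fix a large $L_1$, put $L_{j+1}=L_j^2$, and take $N=L_j/|t_*|$ with $j$ large. By (6.1), $\mathcal D_{\zeta^N}(-L_j)\le L_j^{-\theta}$. Apply Proposition 5.1 successively on $[-L_j,-L_{j-1}],\dots,[-L_2,-L_1]$. The rescaled solution reaches time $-L_1$, with $\mathcal D_{\zeta^N}(-L_1)\le L_1^{-\theta}$.

By dominated convergence,
$$\|\zeta^N\|_Y^2=c\int\min(|\xi|/N,1)\,|\xi|\,|\hat\zeta|^2\,d\xi\to0\qquad(N\to\infty).$$
So for large $j$ we have $\mathcal D_0(-L_1)\le2L_1^{-\theta}\le(4L_1)^{-\theta/2}$. When $\zeta=0$, Proposition 5.1 can be translated in time, and it applies on any interval of length $L-L^{1/2}$. Use it with $L=4L_1$ and exponent $\theta/2$ to pass time $0$. ∎

**Proof of Theorem 1.** The case $s\ge1$ is classical, so let $1/2<s<1$. Compactly supported data have $\psi(0)\in\dot H^{1/2}\cap\dot H^s$. They give global solutions by Proposition 6.1(a) with $\zeta=0$, time translation and time reversal.

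For general data, fix $T>0$. Smoothly removing the data on a sufficiently large ball leaves small data, whose solution exists on $[-T,T]$. Cutting off the original data outside a much larger ball gives a global solution. By finite speed of propagation, these two solutions agree on an annulus for $|t|\le T$. They glue to a solution in $L^4([-T,T]\times\mathbb R^3)$ with the given data. The local theory now gives persistence of regularity, uniqueness and continuous dependence. ∎

## 7. Global existence for critical data

We show that the Duhamel term disperses in the same way as the data. This is the analogue of the short-time decomposition in [D1]. Write $\delta_yF=F^y-F$.

**Lemma 7.1.** *Let $u$ be a solution on $[0,T]$ with $\psi(0)\in\mathcal B$. Let $\chi$ be bounded and measurable, and suppose that for some $c\in(0,T]$,*
$$\|\delta_y\chi\|_{L^\infty([0,c]\times\mathbb R^3)}+\|\delta_y\chi\|_{L^1([c,T]\times\mathbb R^3)}\lesssim|y| .$$
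*Then $\int_0^TS(-t)|D|^{-1}(\chi u^3)\,dt\in\mathcal B$.*

*Proof.* Constants may depend on $u,T,\chi$. Call $F\in L^\infty_tL^1_x\cap L^{4/3}$ *regular* if, for some $\alpha\in(0,1)$,
$$\|t^\alpha\delta_yF\|_{4/3}\lesssim|y|^\alpha .$$
It suffices to check this for $|y|\le1$. Averaging against the Littlewood–Paley kernels gives
$$\|t^\alpha P_KF\|_{4/3}+\|t^\alpha P_{>K}F\|_{4/3}\lesssim K^{-\alpha}. \tag{7.1}$$

*First, $u^3$ is regular.* Take $\alpha=\gamma/16$. Summing (4.5) over dyadic time intervals gives $\|t^\alpha S(t)P_K\psi(0)\|_4\lesssim K^{-\alpha}$. Hence
$$\|t^\alpha\delta_yS(t)\psi(0)\|_4\lesssim\sum_K\min(1,K|y|)K^{-\alpha}\lesssim|y|^\alpha .$$
The operator $|D|^{-1}\sin(t|D|)$ maps $L^{4/3}$ to $L^4$ with norm $O(|t|^{-1/2})$ [S]. By the Stein–Weiss inequality [SW], convolution with $|t|^{-1/2}$ satisfies
$$\big\||t|^\alpha(|\cdot|^{-1/2}*g)\big\|_{L^4(\mathbb R)}\lesssim\||t|^\alpha g\|_{L^{4/3}(\mathbb R)},\qquad 0\le\alpha<1/4.$$
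Thus, on each interval $[0,T']\subset[0,T]$,
$$\|t^\alpha\delta_yu\|_4\le C|y|^\alpha+C\big\|(u^2+(u^y)^2)\,t^\alpha\delta_yu\big\|_{4/3}.$$
Divide $[0,T]$ into finitely many intervals on which $\|u\|_4$ is small, and absorb the last term on each in turn. This gives $\|t^\alpha\delta_yu\|_4\lesssim|y|^\alpha$. Since $u\in L^\infty_tL^3_x\cap L^4$, the function $u^3$ is regular.

*Second, $\chi u^3$ is a sum of two regular functions.* For $\mathbf 1_{t\le c}\chi u^3$ this is immediate. On $[c,T]$, split $u^3$ at frequency $K\sim|y|^{-1/8}$. Using $\|P_{\le K}u^3\|_\infty\lesssim K^3$ and (7.1),
$$\|u^3\delta_y\chi\|_{4/3}\lesssim K^3|y|^{3/4}+K^{-\alpha}\lesssim|y|^{\alpha/8}.$$
So $\mathbf 1_{t>c}\chi u^3$ is regular as well.

*Third, if $F$ is regular, then $\zeta=\int_0^TS(-t)|D|^{-1}F\,dt\in\mathcal B$.* By (2.1), $\zeta\in\dot H^{1/2}$. Write $P_K\zeta=\sum_{n\ge0}\zeta_{K,n}$, where $n=0$ corresponds to the times $Kt<1$, and $n\ge1$ to $2^{n-1}\le Kt<2^n$. By (2.1) and (7.1),
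$$K^{1/2}\|\zeta_{K,n}\|_{L^2}\lesssim2^{-n\alpha}.$$
By (4.2) and (4.3), $\|S(t)|D|^{-1}P_K\|_{L^1\to L^1}\lesssim K^{-1}\langle Kt\rangle$, the case $K|t|\le1$ being trivial. Therefore
$$K^2\|\zeta_{K,n}\|_{L^1}\lesssim4^n .$$
For $1/q=\nu+(1-\nu)/2$, Hölder's inequality gives
$$K^{3/q-1}\|\zeta_{K,n}\|_{L^q}\lesssim2^{n(2\nu-\alpha(1-\nu))}.$$
This is summable in $n$ for small $\nu>0$. Thus $\|\zeta\|_{B_q}<\infty$ with $q<2$. ∎

**Corollary 7.2.** *If $\psi(0)\in\mathcal B$, the solution is global.*

*Proof.* For small $t_*>0$, Lemma 7.1 with $\chi=1$ gives $S(-t_*)\psi(t_*)\in\mathcal B$. Apply Proposition 6.1(a), and then reverse time. ∎

## 8. Scattering: proof of Theorem 2

**The conformal compactification.** We recall the standard facts; see [C, N]. Let $(T,\vartheta)$ denote points of $\mathbb R\times S^3$. The Penrose chart centered at $(T_0,\vartheta_0)$ is given in polar coordinates by
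$$T-T_0\pm\varrho=2\arctan(t\pm|x|),\qquad \varrho=\operatorname{dist}(\vartheta,\vartheta_0).$$
It identifies $\mathbb R^{1+3}$ with $\{|T-T_0|+\varrho<\pi\}$ and preserves light cones. Put $\Omega=\cos(T-T_0)+\cos\varrho$ and $\mathcal P=\partial_T^2-\Delta_{S^3}+1$. If $u=\Omega V$, then $(\partial_t^2-\Delta)u=\Omega^3\mathcal PV$, and the space-time $L^4$ norms of $u$ and $V$ agree on corresponding sets. Equation (1.1) becomes
$$\mathcal PV+V^3=0. \tag{8.1}$$

At $t=0$ we have $(u_0,u_1)=(\Omega V_0,\Omega^2V_1)$ with $\Omega=2/(1+|x|^2)$. This correspondence is an isomorphism between $\mathcal W_2$ and $H^{1/2}\times H^{-1/2}(S^3)$. The Strichartz estimates hold locally in time on $S^3$ [K]. So (8.1) has the same local theory in this space, including the $L^4$ continuation criterion.

Let $\mathcal B(S^3)$ be the space of pairs in $H^{1/2}\times H^{-1/2}(S^3)$ that lie in $B^{3/q-1}_{q,\infty}\times B^{3/q-2}_{q,\infty}$ for some $q<2$. These spaces are locally invariant under smooth multipliers and coordinate changes. For compactly supported distributions on $\mathbb R^3$, the low-frequency conditions in $\mathcal B$ hold automatically. Hence, for data compactly supported in a chart, membership in $\mathcal B(S^3)$ is equivalent to $\psi\in\mathcal B$.

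Now let $(u_0,u_1)\in\mathcal W_p$. By Sobolev embedding we may assume $3/2\le p<2$. A change of variables and Hardy's inequality give
$$\|V_0\|_{W^{1,3/2}}+\|V_1\|_{L^{3/2}}\lesssim\|\nabla u_0\|_{L^{3/2}}+\|\langle x\rangle^{-1}u_0\|_{L^{3/2}}+\|u_1\|_{L^{3/2}}\lesssim\|(u_0,u_1)\|_{\mathcal W_{3/2}}.$$
Complex interpolation with the case $p=2$ shows that $(V_0,V_1)\in\mathcal B(S^3)$.

Let $V$ solve (8.1) with these data at $T=0$, with maximal forward lifespan $[0,T^*)$. We prove that $T^*>\pi$.

**Step 1: $T^*\ge\pi$.** Fix $\vartheta_0\in S^3$ and $T_1<\pi$. The cone
$$\Gamma(\vartheta_0,T_1)=\{T\ge0,\ T+\operatorname{dist}(\vartheta,\vartheta_0)<T_1\}$$
is relatively compact in the chart centered at $(0,\vartheta_0)$. Cut off the data outside a neighborhood of its base. Corollary 7.2 and uniqueness in cones give:

> (∗) On $\Gamma(\vartheta_0,T_1)\cap\{T<T^*\}$, the function $\Omega V$ agrees with a global solution of (1.1) whose data lie in $\mathcal B$.

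If $T^*<\pi$, finitely many such cones cover $[0,T^*]\times S^3$. Then $V\in L^4([0,T^*)\times S^3)$, a contradiction.

**Step 2: $T^*\ne\pi$.** Suppose $T^*=\pi$. By compactness, it suffices to show that for each $\vartheta_0$, the function $V$ is in $L^4$ on the part $T<\pi$ of a neighborhood of $(\pi,\vartheta_0)$.

In the chart centered at $(\pi,\vartheta_0)$, consider the disc $\Sigma=\{t=-1,\ |x|<3\}$. On the cylinder it is a spacelike graph, on which $T$ increases radially from $\pi/2$ to some $T_2<\pi$. Extend it by the constant $T_2$ to a $1$-Lipschitz graph $T=\Theta(\vartheta)$ over $S^3$.

Let $V^\flat$ solve
$$\mathcal PV^\flat=-\mathbf 1_{\{T<\Theta\}}V^3\qquad(T\ge0)$$
with data $(V_0,V_1)$. Let $W$ be the solution of $\mathcal PW=0$ that equals $V^\flat$ for $T\ge T_2$. By finite speed of propagation, $V^\flat=V$ below the graph and $V^\flat=W$ above it. In the chart, each of the three functions solves a wave equation with locally integrable source near $\Sigma$, so its Cauchy data are continuous in $t$ as distributions. Hence $V$ and $W$ have the same Cauchy data on $\Sigma$.

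We claim that the data of $W$ at $T=0$ lie in $\mathcal B(S^3)$. Take a finite smooth partition of unity $\{\chi_j\}$ on $[0,T_2]\times S^3$, subordinate to cones $\Gamma(\vartheta_j,T_1)$ with $T_2<T_1<\pi$. For $T\ge0$, the difference $V^\flat-W$ is the sum of the solutions with sources $-\chi_j\mathbf 1_{\{T<\Theta\}}V^3$ that vanish for large $T$.

The $j$-th solution is compactly supported in the $j$-th cone, so it can be computed in the chart centered at $(0,\vartheta_j)$. In that chart the cutoff $\chi_j\mathbf 1_{\{T<\Theta\}}$ is compactly supported, smooth near $t=0$, and of bounded variation. By (∗) and Lemma 7.1, the data of this solution at time $0$ lie in $\mathcal B$. This proves the claim.

On spherical harmonics of degree $k$, the operator $\sqrt{1-\Delta_{S^3}}$ equals $k+1$. Therefore
$$W(T+\pi,\vartheta)=-W(T,-\vartheta),$$
and the data of $W$ at $T=\pi$ also lie in $\mathcal B(S^3)$.

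Return to the chart centered at $(\pi,\vartheta_0)$. Multiply the data of $\Omega W$ at $t=0$ by a smooth compactly supported cutoff equal to $1$ on $|x|\le5$. This gives $\zeta\in\mathcal B$ such that the free wave $\operatorname{Re}S(t)\zeta$ has the same Cauchy data as $\Omega V$ on $\Sigma$.

By Proposition 6.1(b), the solution of (1.1) with $\psi(-1)=S(-1)\zeta$ belongs to $L^4([-1,0]\times\mathbb R^3)$. By uniqueness in cones, it equals $\Omega V$ on $\{-1\le t<0,\ |x|<2-t\}$. This is the required $L^4$ bound near $(\pi,\vartheta_0)$, and it contradicts $T^*=\pi$.

**Conclusion.** We have shown $T^*>\pi$. The original chart maps $\{t\ge0\}$ into $[0,\pi)\times S^3$, and $u=\Omega V$ there by uniqueness in cones. Hence
$$\|u\|_{L^4([0,\infty)\times\mathbb R^3)}\le\|V\|_{L^4([0,\pi]\times S^3)}<\infty .$$
Time reversal gives $u\in L^4(\mathbb R^{1+3})$, and scattering follows from (2.1). ∎
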